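\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbf R}}
\def\E{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\X{{\mathcal X}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Scaling limits for an erosion equation]{Scaling limits for the
Pastor-Satorras--Rothman erosion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic equation introduced by Pastor-Satorras and Rothman
for the erosion of a tilted landscape, and we determine its large scale
behaviour, at fixed coupling and for both static and thermal noise. Below the
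critical dimension, we prove convergence to a self-similar field whose
exponents depend only on the growth of the nonlinearity. For the cubic model
on the plane with static noise, the roughness and anisotropy exponents are
$2/3$ and $5/3$. The plane is critical for thermal noise. There we show that
the height of the cubic model grows like $(\log t)^{1/3}$, and that its
multipoint distributions have a non-Gaussian limit, given by a stochastic
control problem. The proof splits the noise into frequency bands, and lets
each band diffuse with a coefficient selected by the coarser ones.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the erosion equation of Pastor-Satorras and Rothman
\cite{PR98a,PR98b}:
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\d_t h=\d_x^2A(h)+\Delta_y h+\eta,\quad z=(x,y)\in\R\times\R^{d-1},\ t>0,\\
&h(0,z)=0.
\end{aligned}
\right.
\end{equation}
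Here $h$ is the height of a landscape above an inclined plane, and $x$ is the
downhill direction. The physical dimension is $d=2$. The function $A$ is
continuous, and for some $m>1$ and $c_0>0$,
\begin{equation}\label{eq:A}
(A(a)-A(b))(a-b)\ge c_0|a-b|^{m+1},\qquad
\lim_{|a|\to\infty}\frac{A(a)}{A_*(a)}=1,
\end{equation}
where $A_*(a)=|a|^{m-1}a$. The noise is $\eta=\rho*\xi$, where the
convolution acts on $z$ and $\rho$ is a real Schwartz function of integral
one. There are two choices for $\xi$, each with its critical dimension $d_c$:
\begin{itemize}
\item \emph{static noise} (heterogeneous soil): $\xi=\xi(z)$ is a Gaussian
white noise on $\R^d$, and $d_c=4$;
\item \emph{thermal noise} (rainfall): $\xi=\xi(t,z)$ is a Gaussian white
noise on $\R\times\R^d$, and $d_c=2$.
\end{itemize}

\begin{remark}
After a change of units, the model of \cite{PR98a} is $A(a)=\nu a+a^3$ with
$\nu>0$. It satisfies \eqref{eq:A} with $m=3$. We make no smallness
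assumption on the nonlinearity or on the noise.
\end{remark}

Let $\tau_{t,z}$ denote the translations on the space $\Omega$ of
realizations of $\xi$; for static noise, $\tau_{t,0}$ is the identity. A
random field $u$ is \emph{homogeneous} if $u(t,z)=u(t,0)\circ\tau_{0,z}$, and
we then write $u(t)$ for $u(t,0)$. It is \emph{stationary} if in addition
$u(t)=u(0)\circ\tau_{t,0}$. Let $\mathcal E^q$ be the space of homogeneous
fields such that
\begin{equation*}
\|u\|_{q,T}:=\Big(\frac1T\int_0^T\E|u(t)|^q\,dt\Big)^{1/q}<\infty,
\quad\forall T>0.
\end{equation*}
Set $p=m+1$ and $p'=p/m$. A pair $(X,Y)\in\mathcal E^p\times\mathcal E^{p'}$
is \emph{admissible} for a source $f$ if, once $X$, $Y$ and $f$ are replaced
by zero for $t<0$,
\begin{equation}\label{eq:adm}
\d_tX=\d_x^2Y+\Delta_yX+f\quad\text{in }\mathcal D'(\R\times\R^d),
\text{ almost surely}.
\end{equation}
A solution of \eqref{eq:main} is a field $h\in\mathcal E^p$ such that
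$(h,A(h))$ is admissible for $\eta$. Proposition~\ref{prop:exist} provides a
unique solution, which is continuous on $]0,\infty[$ with values in
$L^1(\Omega)$.
\smallbreak

The question raised in \cite{PR98a,PR98b} is to find the exponents $\alpha$
(roughness) and $\zeta$ (anisotropy) such that transverse distances $R$ go
with downhill distances $R^\zeta$ and heights $R^\alpha$. For the cubic model
with static noise and $d=2$, a one-loop computation gave $\alpha=5/6$ and
$\zeta=4/3$. Antonov and Kakin \cite{AK17} then observed that renormalization
generates infinitely many couplings, so that this computation is not
consistent; see also \cite{AKL20}. Using a truncated functional
renormalization group, Duclut and Delamotte \cite{DD17} found numerically a
line of fixed points, indexed by the growth of the nonlinearity. For thermal
noise and $d=2$ their line shrinks to the Edwards--Wilkinson fixed point, that
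is, to the linear equation. Related predictions for the stochastic porous
medium equation are given in \cite{BFLR,Be26}. As far as we know, none of
these scaling laws has been proved.

On the mathematical side, the Cauchy problem for stochastic porous medium
equations is treated for instance in \cite{BDR16,DGG}. In the critical
dimension, the closest result is due to Dunlap and Gu \cite{DG22}, who extend
\cite{CSZ17}; see also \cite{DGr}. They describe the multipoint statistics of
a semilinear heat equation with multiplicative noise by a forward-backward
stochastic differential equation. Their noise is attenuated logarithmically,
and their nonlinearity is Lipschitz. At fixed coupling, a Gaussian limit is
obtained in \cite{CKM26} for Burgers type equations, with the help of an
explicit invariant measure. In \eqref{eq:main} the nonlinearity is superlinear
and lies in the term of highest order, and we have no such measure at our
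disposal.
\smallbreak

We compare \eqref{eq:main} with the linear problems
\begin{equation}\label{eq:lin}
\d_tZ=D\,\d_x^2Z+\Delta_yZ+\eta,\qquad D>0.
\end{equation}
Suppose that $d=d_c$. The variance of $Z(T)$ is then asymptotic to
$\gamma D^{-1/2}\log T$, where
\begin{equation*}
\gamma=\frac1{8\pi}\ \text{ (thermal noise)},\qquad
\gamma=\frac1{16\pi^2}\ \text{ (static noise)},
\end{equation*}
and all dyadic scales between $1$ and $\sqrt T$ contribute equally. We will
see that $D$ may be chosen anew at each scale, as a function of the larger
scales. With $\sigma=D^{-1/4}$, a scale adds an increment $\sigma\,dB$ to the
height $X$ in \eqref{eq:adm}, and an increment $D\sigma\,dB=\sigma^{-3}dB$ to
$Y$. The requirement $Y=A_*(X)$ is the Euler--Lagrange equation of
\begin{equation}\label{eq:J}
J(\sigma)=\E\Big[\frac1p\Big|\int_0^1\sigma_s\,dB_s\Big|^p
+\frac12\int_0^1\sigma_s^{-2}\,ds\Big].
\end{equation}
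Here $B$ is a standard Brownian motion, and $\sigma\ge0$ is predictable for
its filtration, with $\E(\int_0^1\sigma^2)^{p/2}<\infty$. By
Lemma~\ref{lem:control}, $J$ has a unique minimizer $\sigma$, and we set
$\X=\X(B)=\int_0^1\sigma\,dB$. We can now state our two results.

\begin{theorem}\label{th:sub}
Let $1\le d<d_c$, and set
\begin{equation}\label{eq:exp}
\alpha=\frac{2(d_c-d)}{m+3},\qquad \zeta=1+\frac{m-1}2\,\alpha.
\end{equation}
Let $h_*$ be the solution of \eqref{eq:main} with $A=A_*$ and $\eta=\xi$. As
$R\to\infty$, the finite dimensional distributions of
\begin{equation*}
h_R(t,x,y)=R^{-\alpha}h(R^2t,R^\zeta x,Ry)
\end{equation*}
converge in the Wasserstein distance $\mathcal W_1$ to those of $h_*$, whose
law is invariant under this rescaling. Moreover, for $1\le q\le m+1$ and
$z=(x,y)\ne0$, as $t\to\infty$,
\begin{gather*}
\E|h(t)|\sim c\,t^{\alpha/2},\qquad \|h\|_{q,t}\sim c_q\,t^{\alpha/2},\\
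\E\big|h(t,t^{\zeta/2}x,t^{1/2}y)-h(t,0)\big|\sim S(z)\,t^{\alpha/2}.
\end{gather*}
The numbers $c$, $c_q$, $S(z)$ are positive, do not depend on $\rho$, and
depend on $A$ only through $m$. The function $S$ is continuous, tends to zero
at the origin, and has a positive limit at infinity.
\end{theorem}

\begin{theorem}\label{th:crit}
Let $d=d_c$, and set $H=H(T)=(\gamma\log T)^{2/(m+3)}$. Let $z_1,\dots,z_n$
be points depending on $T$ such that, as $T\to\infty$,
\begin{equation}\label{eq:points}
\frac{\log(1+|z_i-z_l|^2)}{\log T}\longrightarrow\theta_{il}\in[0,\infty].
\end{equation}
Let $B^1,\dots,B^n$ be jointly Gaussian Brownian motions with
$\E[B^i_sB^l_{s'}]=\min\big(s,s',(1-\theta_{il})_+\big)$. Then, in the
distance $\mathcal W_1$,
\begin{equation*}
H^{-1}\big(h(T,z_1),\dots,h(T,z_n)\big)\longrightarrow
\big(\X(B^1),\dots,\X(B^n)\big).
\end{equation*}
Moreover $\|h\|_{q,T}\sim\|\X\|_{L^q}H$ for $1\le q\le m+1$. The random
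variable $\X$ is symmetric, is not zero, and is not Gaussian.
\end{theorem}

\begin{remark}
The exponents \eqref{eq:exp} are those which follow from formulas (26), (27)
and (35) of \cite{DD17}. Theorem~\ref{th:sub} thus proves that the predicted
line of fixed points exists, and that the point of index $m$ attracts every
model satisfying \eqref{eq:A}. For the cubic model on the plane, static noise
gives $\alpha=2/3$ and $\zeta=5/3$. Thermal noise gives heights of order
$(\log t)^{1/3}$ with a non-Gaussian limit, whereas the Edwards--Wilkinson
height is Gaussian and of order $(\log t)^{1/2}$. For $d>d_c$, $\E|h(t)|$
stays bounded (Remark~\ref{rem:super}).
\end{remark}

\begin{remark}
These exponents are global ones: they govern the width of the surface and its
correlation lengths. Local exponents, given by the rate at which $S$ vanishes
at the origin, may differ \cite{BFLR}, and we do not determine them. Moments
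of order $q>1$ are obtained in time average only.
\end{remark}

Both proofs rest on one stability estimate: an admissible pair $(X,Y)$ is
close to the solution as soon as $A(X)-Y$ is small, with a constant
independent of $T$. We obtain it by adapting the $H^{-1}$ argument of Br\'ezis
and Crandall \cite{BC79} to homogeneous fields. In the critical dimension, we
construct such a pair with correctors in the style of reiterated
homogenization \cite{BLP78}. The idea of separating the scales by gaps which
carry a negligible part of the noise is taken from \cite{DG22}.

Section~\ref{sec:prelim} collects facts on Gaussian fields, on time averages
and on the functional $J$. The stability estimate and the Cauchy problem are
the object of Section~\ref{sec:flow}. Section~\ref{sec:error} contains the
approximate solution and its error estimate. The two theorems are proved in
Section~\ref{sec:proofs}.
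\bigskip

\noindent\textbf{Notations.}\\
- The variables dual to $t$ and $z=(x,y)$ are $\omega$ and $K=(k,k')$, and
$\hat\rho(K)=\int e^{-iK\cdot z}\rho(z)\,dz$. We set
\begin{equation*}
P_D=i\omega+Dk^2+|k'|^2,\qquad r=|P_1|^{1/2}.
\end{equation*}
- We write $A_n\to A$ when $\sup_a|A_n(a)-A(a)|/(1+|a|^m)\to0$. The functions
$A^\lambda(a)=\lambda^{-m}A(\lambda a)$ satisfy \eqref{eq:A} with the same
$c_0$, and $A^\lambda\to A_*$ as $\lambda\to\infty$. In particular $A_*$
satisfies \eqref{eq:A} with the same $c_0$.\\
- $L^q$ is the Lebesgue space of the underlying probability space.

\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of the Gaussian fields}

The spectral measure of $\xi$ is
\begin{equation*}
d\mu=(2\pi)^{-d}\delta_0(d\omega)\,dK\ \text{ (static)},\qquad
d\mu=(2\pi)^{-d-1}d\omega\,dK\ \text{ (thermal)}.
\end{equation*}
It is homogeneous of degree $d+4-d_c$ under the dilations
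$(\omega,K)\mapsto(\lambda^2\omega,\lambda K)$. Let $\Sigma\in L^2(\mu)$
satisfy $\Sigma(-\omega,-K)=\overline{\Sigma(\omega,K)}$. Applied to $\xi$,
the Fourier multiplier $\Sigma$ gives a real stationary Gaussian field
$\xi_\Sigma$, which we call the field with symbol $\Sigma$. We have
\begin{equation}\label{eq:cov}
\E\big[\xi_\Sigma(t,z)\,\xi_{\Sigma'}(t,0)\big]
=\int e^{iK\cdot z}\,\Sigma\,\overline{\Sigma'}\,d\mu.
\end{equation}
For a source $f$, let $Z[f](t)=\int_0^te^{(t-s)\Delta}f(s)\,ds$. If
$Z[f]\in\mathcal E^p$, then $(Z[f],Z[f])$ is admissible for $f$. The variable
$Z[\eta](t)$ is the value at time $t$ of the field with symbol
$\hat\rho\,(1-e^{-tP_1})/P_1$, so
\begin{equation}\label{eq:Zvar}
\E|Z[\eta](t)|^2\le4\int|\hat\rho|^2\min(t^2,r^{-4})\,d\mu<\infty.
\end{equation}
By homogeneity, the integral is bounded in $t$ if $d>d_c$, and it remains
finite with $\hat\rho\equiv1$ if $d<d_c$. We use freely that all the moments
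of a centered Gaussian variable are comparable.

\begin{lemma}\label{lem:mu}
Let $d=d_c$, $D>0$ and $0<a\le b$. Then
\begin{gather}
\int_{a\le r<b}|P_D|^{-2}\,d\mu=2\gamma D^{-1/2}\log\frac ba,\label{eq:shell}\\
\int_{r\ge a}\min\big(1,b^2|K|^{-2}\big)\,r^{-4}\,d\mu
\le C\Big(1+\log\frac ba\Big).\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
The measure $|P_D|^{-2}d\mu$ is invariant under dilations, so the first
integral equals $c(D)\log(b/a)$. The substitution $k\mapsto k/\sqrt D$ changes
$r$ by a bounded factor. Letting $b/a\to\infty$, we get $c(D)=D^{-1/2}c(1)$.
For static noise $r=|K|$, and $c(1)=2\pi^2(2\pi)^{-4}$. For thermal noise,
\begin{equation*}
\int_\R r^{-4}\,d\omega=\pi|K|^{-2},\qquad
\int_\R\one_{r\ge1}\,r^{-4}\,d\omega\le C\min(1,|K|^{-2}).
\end{equation*}
By the second formula, the sets $\{|K|<\lambda\le r\}$ have finite measure for
$r^{-4}d\mu$, independent of $\lambda$. We may therefore compute $c(1)$ on
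$\{a\le|K|<b\}$, and the first formula gives $c(1)=1/(4\pi)$.

In \eqref{eq:tail}, the region $a\le r<b$ is handled by \eqref{eq:shell}. The
integral over $r\ge b$ does not depend on $b$. It is finite: this is clear for
static noise, and follows from the second formula for thermal noise.
\end{proof}

\subsection{From time averages to fixed times}

Let $\mathcal G$ be the set of continuous maps $g:\,]0,\infty[\,\to L^1$,
integrable on bounded intervals, such that
\begin{equation}\label{eq:G}
\|g(t+s)-g(t)\|_{L^1}\le\frac1t\int_0^t\|g(t'+s)-g(t')\|_{L^1}\,dt',
\quad\forall s,t>0.
\end{equation}

\begin{lemma}\label{lem:G}
$(1)$ Suppose that $g_n\in\mathcal G$ converges in $L^1(0,T;L^1)$ for every
$T$. Then it converges locally uniformly on $]0,\infty[$, and the limit
belongs to $\mathcal G$.\\
$(2)$ For $g\in\mathcal G$, $U\in L^1$ and $T>0$,
\begin{equation*}
\|g(T)-U\|_{L^1}\le\frac6T\int_0^T\|g(t)-U\|_{L^1}\,dt.
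\end{equation*}
\end{lemma}

\begin{proof}
Along a convergent sequence, the integral in \eqref{eq:G} tends to zero with
$s$, uniformly in $n$ and for bounded $t$. Hence on a compact subinterval of
$]0,\infty[$ the maps $g_n$ have a common modulus of continuity $\varpi$. Then
\begin{equation*}
\|g_n(t)-g_l(t)\|_{L^1}\le2\varpi(s)+\frac1s\int_t^{t+s}\|g_n-g_l\|_{L^1},
\end{equation*}
which proves the first point.

For the second, let $\delta$ be the mean of $\|g-U\|_{L^1}$ on $[0,T]$. There
is $t\in[T/2,T]$ such that $\|g(t)-U\|_{L^1}\le2\delta$. With $s=T-t$,
\eqref{eq:G} and the triangle inequality give
$\|g(T)-g(t)\|_{L^1}\le2T\delta/t\le4\delta$.
\end{proof}

\subsection{The control problem}

For $1<q<\infty$, let $\mathcal H^q$ be the space of predictable processes
with $\E(\int_0^1\sigma^2)^{q/2}<\infty$. By the Burkholder--Davis--Gundy and
Doob inequalities and the martingale representation theorem \cite{RY99}, the
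map $\sigma\mapsto\int_0^1\sigma\,dB$ is an isomorphism from $\mathcal H^q$
onto the centered functionals of $B$ in $L^q$.

\begin{lemma}\label{lem:control}
The functional \eqref{eq:J} has a unique minimizer $\sigma$ among the
nonnegative elements of $\mathcal H^p$. The variable $\X=\int_0^1\sigma\,dB$
is symmetric, nonzero and not Gaussian. Moreover
$\sigma^{-3}\in\mathcal H^{p'}$, and
\begin{equation}\label{eq:EL}
A_*(\X)=\int_0^1\sigma_s^{-3}\,dB_s.
\end{equation}
\end{lemma}

\begin{proof}
The space $\mathcal H^p$ is reflexive. The functional $J$ is coercive, lower
semicontinuous by Fatou's lemma, and strictly convex where it is finite. It
therefore has a unique minimizer, which is positive almost everywhere. In
particular $\X\ne0$. By uniqueness $\sigma$ is unchanged under $B\mapsto-B$.
Hence $\X$ is symmetric and $A_*(\X)$ is centered. Write
$A_*(\X)=\int_0^1\vartheta\,dB$ with $\vartheta\in\mathcal H^{p'}$. For
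$\varphi$ bounded and predictable, we differentiate
$J(\sigma(1+\lambda\varphi))$ at $\lambda=0$:
\begin{equation*}
\E\int_0^1\sigma^{-2}\varphi\,ds
=\E\Big[A_*(\X)\int_0^1\sigma\varphi\,dB\Big]
=\E\int_0^1\vartheta\sigma\varphi\,ds.
\end{equation*}
Thus $\vartheta=\sigma^{-3}$.

Suppose that $\X$ is Gaussian, with variance $v=\E\int_0^1\sigma^2$. Jensen's
inequality gives $\E\int_0^1\sigma^{-2}\ge1/v$, so $J(\sqrt v)\le J(\sigma)$
and $\sigma\equiv\sqrt v$. Then \eqref{eq:EL} reads
$A_*(\sqrt v\,B_1)=v^{-3/2}B_1$, which is false since $m>1$.
\end{proof}

\begin{lemma}\label{lem:simple}
Let $\delta>0$. There exist a partition $0=s_0<\dots<s_N=1$, which may be
required to contain any given finite subset of $[0,1]$, and Borel functions
$\sigma_j:\R^{j-1}\to\,]0,\infty[$ taking finitely many values, such that
\begin{equation*}
\Big\|\X-\sum_{j=1}^N\sigma_j\beta_j\Big\|_{L^p}\le\delta,\qquad
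\Big\|A_*(\X)-\sum_{j=1}^N\sigma_j^{-3}\beta_j\Big\|_{L^{p'}}\le\delta.
\end{equation*}
Here $\beta_j=B_{s_j}-B_{s_{j-1}}$ and
$\sigma_j=\sigma_j(\beta_1,\dots,\beta_{j-1})$.
\end{lemma}

\begin{proof}
For $L\ge1$, the truncation $\sigma^L$ of $\sigma$ to $[1/L,L]$ satisfies
$\sigma^L\le\sigma+1$ and $(\sigma^L)^{-3}\le\sigma^{-3}+1$. By dominated
convergence, $\sigma^L\to\sigma$ in $\mathcal H^p$ and
$(\sigma^L)^{-3}\to\sigma^{-3}$ in $\mathcal H^{p'}$.

The predictable $\sigma$-field is generated by the sets $]s,s']\times\Lambda$,
where $\Lambda$ depends on finitely many values of $B$ on $[0,s]$. Hence
$\sigma^L$ is a limit in measure of processes
$\sum_j\sigma_j\one_{]s_{j-1},s_j]}$ of the stated form, with values in
$[1/L,L]$. We conclude by bounded convergence and \eqref{eq:EL}. Refining the
partition does not change the two sums.
\end{proof}

\section{Estimates on the nonlinear flow}\label{sec:flow}

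\subsection{Stability estimates}

\begin{lemma}\label{lem:mono}
If $(v,w)$ is admissible for the source $0$, then
\begin{equation*}
\int_0^T\E[v(t)w(t)]\,dt\le0,\quad\forall T>0.
\end{equation*}
\end{lemma}

\begin{proof}
Convolve $v$ and $w$ in $(t,z)$ with a mollifier supported in $\{t>0\}$. This
preserves admissibility, and the regularized fields converge in
$\|\cdot\|_{p,T}$ and $\|\cdot\|_{p',T}$ respectively. We may thus assume that
$v$ and $w$ are smooth functions of $(t,z)$ with values in $L^p$ and $L^{p'}$,
which vanish for $t\le0$. By homogeneity, we can integrate by parts in $z$
under the expectation.

For $\lambda>0$, let $Q=(\lambda^2-\d_x^2)^{-1}$ be the convolution in $x$
with $e^{-\lambda|x|}/(2\lambda)$. This operator is symmetric, and
$\lambda^2Q$ is a contraction of every $L^q$. It is nonnegative, since
$\E[fQf]=\lambda^2\E|Qf|^2+\E|\d_xQf|^2$. The equation for $v$ yields
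\begin{equation*}
\frac12\frac d{dt}\E[vQv]
=\E[w\,\d_x^2Qv]-\E[\nabla_yv\cdot Q\nabla_yv]
\le\E[w\,v_\lambda]-\E[wv],
\end{equation*}
where $v_\lambda=\lambda^2Qv$. Therefore
$\int_0^T\E[wv]\le\int_0^T\E[w\,v_\lambda]$. Now
\begin{equation*}
\d_tv_\lambda-\Delta_yv_\lambda=\lambda^2(\lambda^2Q-1)w,\qquad v_\lambda(0)=0,
\end{equation*}
and Duhamel's formula gives
$\|v_\lambda\|_{p',T}\le2\lambda^2T\|w\|_{p',T}$. Since $v_\lambda$ is bounded
in $L^p(]0,T[\times\Omega)$, it tends weakly to zero in this space as
$\lambda\to0$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $h$ solve \eqref{eq:main} with a source $f$, and let $(X,Y)$ be admissible
for $f$. Then for all $T>0$,
\begin{equation*}
c_0\|h-X\|_{p,T}^m\le\|A(X)-Y\|_{p',T}.
\end{equation*}
In particular, there is at most one solution.
\end{proposition}

\begin{proof}
We use \eqref{eq:A}, and then Lemma~\ref{lem:mono} for the pair
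$(h-X,A(h)-Y)$:
\begin{align*}
c_0\|h-X\|_{p,T}^p&\le\frac1T\int_0^T\E\big[(h-X)(A(h)-A(X))\big]\,dt\\
&\le\frac1T\int_0^T\E\big[(h-X)(Y-A(X))\big]\,dt.
\end{align*}
It remains to apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $A_n$ and $A$ satisfy \eqref{eq:A} with the same $c_0$, and $A_n\to A$.
Let $f_n$ and $f$ be sources such that $Z[f_n]\to Z[f]$ in $\mathcal E^p$. If
$h_n$ solves \eqref{eq:main} with data $(A_n,f_n)$, then $h_n$ converges in
$\mathcal E^p$ to a solution with data $(A,f)$.
\end{lemma}

\begin{proof}
Fix $T$ and write $Z_n=Z[f_n]$. Proposition~\ref{prop:stab} with $X=Y=Z_n$
shows that $\|h_n\|_{p,T}$ is bounded. The pairs
$(v_n,w_n)=(h_n-Z_n,A_n(h_n)-Z_n)$ are admissible for the source $0$. As
$n,l\to\infty$,
\begin{equation*}
v_n-v_l=h_n-h_l+o(1),\qquad w_n-w_l=A(h_n)-A(h_l)+o(1),
\end{equation*}
in $\|\cdot\|_{p,T}$ and $\|\cdot\|_{p',T}$ respectively. By
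Lemma~\ref{lem:mono} and \eqref{eq:A}, $\|h_n-h_l\|_{p,T}\to0$. Let $h$ be the
limit. Since $A$ is continuous and $|A(a)|\le C(1+|a|^m)$, we have
$A_n(h_n)\to A(h)$ in $\mathcal E^{p'}$. Hence $(h-Z[f],A(h)-Z[f])$ is
admissible for the source $0$.
\end{proof}

\subsection{Existence and estimates at a fixed time}

\begin{proposition}\label{prop:exist}
Let $A$ satisfy \eqref{eq:A}. Let $\eta=\rho*\xi$ for any real Schwartz
function $\rho$, or $\eta=\xi$ if $d<d_c$. Then \eqref{eq:main} has a unique
solution, and $t\mapsto h(t)\circ\tau_{-t,0}$ belongs to $\mathcal G$.
Moreover, for every stationary field $U\in\mathcal E^1$ and every $T>0$,
\begin{equation}\label{eq:fixed}
\E|h(T)-U(T)|\le6\|h-U\|_{1,T}.
\end{equation}
\end{proposition}

\begin{proof}
Mollifying $A$ and adding $a/n$, we obtain smooth functions $A_n\to A$ which
satisfy \eqref{eq:A} with the same $c_0$, and $A_n'\ge1/n$. Let $\varrho_n$ be
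an approximate identity in $C_c^\infty(\R\times\R^d)$. Let $f_n$ be the
convolution of $\varrho_n$ with a truncation of $\varrho_n*\eta$, at a level so
large that $\|f_n(0)-(\varrho_n*\varrho_n*\eta)(0)\|_{L^p}\le1/n$. The field
$f_n$ is stationary. It is bounded by a deterministic constant, and so is each
of its derivatives. By \eqref{eq:cov}, \eqref{eq:Zvar} and dominated
convergence, $Z[f_n]\to Z[\eta]$ in $\mathcal E^p$.

For each realization, the problem with data $(A_n,f_n)$ has a unique classical
solution $h_n$ which is bounded, together with $\d_th_n$, $\nabla h_n$ and
$\nabla^2h_n$, on every strip $[0,T]\times\R^d$, and the bounds are
deterministic \cite[Chapter~V, Theorem~8.1]{LSU68}. Indeed the maximum
principle gives $|h_n|\le t\sup|f_n|$, and the equation is uniformly parabolic
in this range. By uniqueness, $h_n$ is homogeneous. Lemma~\ref{lem:limit}
shows that $h_n$ converges in $\mathcal E^p$ to a solution $h$.

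Fix $s>0$. Since $f_n$ is stationary, $\tilde h_n(t)=h_n(t-s)\circ\tau_{s,0}$
solves the same equation as $h_n$ for $t>s$. As $A_n$ is increasing, Kato's
inequality gives, in the sense of distributions,
\begin{equation*}
\d_t|h_n-\tilde h_n|\le\d_x^2|A_n(h_n)-A_n(\tilde h_n)|
+\Delta_y|h_n-\tilde h_n|.
\end{equation*}
The right-hand side has zero expectation, by homogeneity. With
$g_n(t)=h_n(t)\circ\tau_{-t,0}$, we infer that
\begin{equation*}
t\longmapsto\|g_n(t+s)-g_n(t)\|_{L^1}=\E|h_n(t+s)-\tilde h_n(t+s)|
\end{equation*}
is nonincreasing. Hence $g_n\in\mathcal G$. The two points of
Lemma~\ref{lem:G} give the remaining assertions.
\end{proof}

\begin{remark}\label{rem:super}
If $d>d_c$, then $\|Z[\eta]\|_{p,T}$ is bounded in $T$, by \eqref{eq:Zvar}.
Proposition~\ref{prop:stab} with $X=Y=Z[\eta]$ shows that $\|h\|_{p,T}$ is
bounded. So is $\E|h(T)|$, by \eqref{eq:fixed} with $U=0$.
\end{remark}

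\section{Error estimate in the critical dimension}\label{sec:error}

In this section $d=d_c$ and $T$ is large. Set
\begin{equation*}
\ell=H^{(m-1)/2},\qquad \eps=H^{-1}\ell^{-1/2}=(\gamma\log T)^{-1/2},\qquad
\hat\rho_T(k,k')=\hat\rho(k/\ell,k').
\end{equation*}
By the scaling of white noise and by uniqueness, the field
$H^{-1}h(t,\ell x,y)$ has the law of the solution $u$ of
\begin{equation}\label{eq:u}
\d_tu=\d_x^2A^H(u)+\Delta_yu+\eta_T,\qquad u(0)=0,\qquad
\eta_T=\eps\,\rho_T*\xi.
\end{equation}
Since $\ell$ is a power of $\log T$, the change of variables does not affect
\eqref{eq:points}. From now on, $z_1,\dots,z_n$ denote the rescaled points.

Fix $\delta\in\,]0,1[$. Take $s_j$ and $\sigma_j$ from Lemma~\ref{lem:simple},
with a partition containing all the numbers $(1-\theta_{il})_+$. Let $\D$ be
the finite set consisting of $1$ and of the values of the functions
$\sigma_j^{-4}$. The constants $C$ may depend on these choices, but not on
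$T$. We introduce the disjoint frequency bands
\begin{equation*}
\B_j=\{M\kappa_{j-1}\le r<\kappa_j\},\quad1\le j\le N,\qquad
\kappa_j=T^{(s_j-1)/2},\quad M=\log T.
\end{equation*}
For $D\in\D$, let $Z_{j,D}$ and $\Psi_{j,D}$ be the smooth stationary fields
with symbols
\begin{equation*}
\frac{\eps\hat\rho_T\one_{\B_j}}{P_D}\qquad\text{and}\qquad
(D-1)\,\frac{\eps\hat\rho_T\one_{\B_j}}{P_DP_1}.
\end{equation*}
Thus $Z_{j,D}$ solves \eqref{eq:lin} with the part of $\eta_T$ which lies in
$\B_j$. The identities $-(D-1)k^2=P_1-P_D$ and
$(D-1)(i\omega+|k'|^2)=DP_1-P_D$ give
\begin{equation}\label{eq:pot}
\d_x^2\Psi_{j,D}=Z_{j,D}-Z_{j,1},\qquad
(\d_t-\Delta_y)\Psi_{j,D}=DZ_{j,D}-Z_{j,1}.
\end{equation}
We write $\mathbf Z_j=(Z_{j,D})_{D\in\D}$ and
$\mathbf Z=(\mathbf Z_1,\dots,\mathbf Z_N)$.

\subsection{Estimates on the frequency bands}

\begin{lemma}\label{lem:bands}
Let $1\le q<\infty$.\\
$(1)$ At any point $(t,z)$, with norms taken in $L^q$,
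\begin{gather*}
\|Z_{j,D}\|\le C,\qquad\|\nabla Z_{j,D}\|\le C\kappa_j,\qquad
\|\nabla^2Z_{j,D}\|+\|\d_tZ_{j,D}\|\le C\kappa_j^2,\\
\|\Psi_{j,D}\|\le C(M\kappa_{j-1})^{-2},\qquad
\|\nabla\Psi_{j,D}\|\le C(M\kappa_{j-1})^{-1}.
\end{gather*}
$(2)$ As $T\to\infty$, $\big\|Z[\eta_T]-\sum_jZ_{j,1}\big\|_{q,T}\to0$.
\end{lemma}

\begin{proof}
We have $|K|\le r$, $|\omega|\le r^2$ and $|P_D|\ge r^2/C$. Moreover
$\eps^2\int_{\B_j}r^{-4}d\mu\le1$, by \eqref{eq:shell}. The first point now
follows from \eqref{eq:cov}.

Let $\B=\bigcup_j\B_j$ and $0<t\le T$. The difference in the second point has
variance
\begin{equation*}
\eps^2\int|\hat\rho_T|^2\,\big|1-\one_\B-e^{-tP_1}\big|^2\,r^{-4}\,d\mu
\end{equation*}
at time $t$. The set $\{r<\kappa_0\}$ has measure $CT^{-2}$, and the integrand
is at most $CT^2$ there. On $\{r\ge\kappa_0\}$ we treat the terms $e^{-tP_1}$
and $1-\one_\B$ separately. Since
$|e^{-tP_1}|^2\le\min(1,t^{-1}|K|^{-2})$, the first contributes at most
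$C(1+\log(T/t))$ to the integral, by \eqref{eq:tail}. The second lives on the
gaps $\{\kappa_{j-1}\le r<M\kappa_{j-1}\}$ and on $\{r\ge1\}$. The gaps
contribute at most $C\log M$, by \eqref{eq:shell}. The last set contributes at
most $C(1+\log\ell)$, by \eqref{eq:tail} and the bound
$|\hat\rho_T|^2\le C\min(1,\ell^2|K|^{-2})$. The variance is therefore at most
\begin{equation*}
C\,\frac{\log\log T+\log(T/t)}{\log T}.
\end{equation*}
We raise this bound to the power $q/2$ and average over $t\in\,]0,T]$.
\end{proof}

\begin{lemma}\label{lem:law}
As $T\to\infty$, the vectors $\mathbf Z(T,z_i)$, $1\le i\le n$, converge
jointly in law to centered Gaussian vectors
$\mathbf W^i=(\mathbf W^i_1,\dots,\mathbf W^i_N)$, with the following
properties.
\begin{enumerate}
\item The families $(\mathbf W^i_j)_{1\le i\le n}$, $1\le j\le N$, are
independent.
\item Each $\mathbf W^i$ has the law of one vector $\mathbf W=(W_{j,D})$, and
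$\E W_{j,D}^2=(s_j-s_{j-1})D^{-1/2}$.
\item If $s_j\le1-\theta_{il}$, then $\mathbf W^i_j=\mathbf W^l_j$. Otherwise
these two vectors are uncorrelated.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors are jointly Gaussian, and different bands are independent. It
suffices to compute the limits of the covariances within one band. Set
\begin{equation*}
\Gamma(z)=\Gamma_{D,D'}(z)=\int_{1\le r<e}
\frac{e^{iK\cdot z}}{P_D\overline{P_{D'}}}\,d\mu.
\end{equation*}
This function is continuous and bounded. It tends to zero at infinity, by the
Riemann--Lebesgue lemma. By homogeneity, the same integral over
$\{\lambda\le r<e\lambda\}$ equals $\Gamma(\lambda z)$. Also
$|\hat\rho_T|^2=1+O(r)$, and $r^{-3}$ is $\mu$-integrable on $\{r\le1\}$.
Hence, uniformly in $z$,
\begin{align*}
\E[Z_{j,D}(T,z)Z_{j,D'}(T,0)]
&=\eps^2\int_{\kappa_{j-1}}^{\kappa_j}\Gamma(\lambda z)\,\frac{d\lambda}\lambda
+O(\eps^2\log M)\\
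&=\frac1{2\gamma}\int_{s_{j-1}}^{s_j}\Gamma\big(T^{(s-1)/2}z\big)\,ds+o(1).
\end{align*}
Take $z=z_i-z_l$ and $0<s<1$. By \eqref{eq:points}, $T^{(s-1)/2}|z|$ tends to
zero if $s<1-\theta_{il}$, and to infinity if $s>1-\theta_{il}$. In view of
the choice of the partition, the covariance tends to
$(s_j-s_{j-1})\Gamma_{D,D'}(0)/(2\gamma)$ if $s_j\le1-\theta_{il}$, and to zero
otherwise. Finally $\Gamma_{D,D}(0)=2\gamma D^{-1/2}$, by \eqref{eq:shell}.
\end{proof}

\subsection{The approximate solution}

We first carry out the selection of the diffusion coefficients on the limit
vector $\mathbf W$. Define, successively for $j=1,\dots,N$,
\begin{equation}\label{eq:select}
D_j=\sigma_j(\beta_1,\dots,\beta_{j-1})^{-4},\qquad
\beta_j=D_j^{1/4}\,W_{j,D_j}.
\end{equation}
The variable $D_j$ is a function of $\mathbf W_1,\dots,\mathbf W_{j-1}$.
Conditionally on these vectors, $\beta_j$ is a centered Gaussian variable with
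variance $s_j-s_{j-1}$. So $(\beta_j)$ has the law of the Brownian increments
of Lemma~\ref{lem:simple}.

Given functions $\varphi_{j,D}$ of $\mathbf W_1,\dots,\mathbf W_{j-1}$
(constants for $j=1$), set
\begin{align*}
F(\mathbf W)&=\sum_{j=1}^N\Big(W_{j,1}
+\sum_{D\in\D}\varphi_{j,D}\,(W_{j,D}-W_{j,1})\Big),\\
G(\mathbf W)&=\sum_{j=1}^N\Big(W_{j,1}
+\sum_{D\in\D}\varphi_{j,D}\,(DW_{j,D}-W_{j,1})\Big).
\end{align*}
For $\varphi_{j,D}=\one_{D_j=D}$, these sums equal $\sum\sigma_j\beta_j$ and
$\sum\sigma_j^{-3}\beta_j$. Approximating the indicator functions in $L^{2p}$,
we fix smooth functions $\varphi_{j,D}$, bounded together with their
derivatives, such that
\begin{equation}\label{eq:FG}
\Big\|F(\mathbf W)-\sum_j\sigma_j\beta_j\Big\|_{L^p}\le\delta,\qquad
\Big\|G(\mathbf W)-\sum_j\sigma_j^{-3}\beta_j\Big\|_{L^p}\le\delta.
\end{equation}
The functions $F$ and $G$ are continuous, have linear growth, and do not
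depend on $T$. The map $A_*$ is Lipschitz from bounded subsets of $L^p$ to
$L^{p'}$. Hence Lemma~\ref{lem:simple} and \eqref{eq:FG} give
\begin{equation}\label{eq:defect}
\|A_*(F(\mathbf W))-G(\mathbf W)\|_{L^{p'}}\le C_m\delta,
\end{equation}
where $C_m$ depends only on $m$.

\begin{proposition}[Error estimate]\label{prop:error}
The solution of \eqref{eq:u} satisfies
\begin{equation*}
\limsup_{T\to\infty}\|u-F(\mathbf Z)\|_{p,T}\le(C_m\delta/c_0)^{1/m}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Phi_{j,D}=\varphi_{j,D}(\mathbf Z_1,\dots,\mathbf Z_{j-1})$. These
fields are bounded. By Lemma~\ref{lem:bands} and the chain rule, in every
$L^q$ with $q<\infty$,
\begin{equation}\label{eq:slow}
\|\nabla\Phi_{j,D}\|\le C\kappa_{j-1},\qquad
\|\nabla^2\Phi_{j,D}\|+\|\d_t\Phi_{j,D}\|\le C\kappa_{j-1}^2.
\end{equation}
Let $\chi$ be a smooth function, equal to $0$ on $]-\infty,1/2]$ and to $1$ on
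$[1,\infty[$. Set
\begin{gather*}
\Psi=\chi(Mt/T)\sum_{j,D}\Phi_{j,D}\Psi_{j,D},\\
X=Z[\eta_T]+\d_x^2\Psi,\qquad Y=Z[\eta_T]+(\d_t-\Delta_y)\Psi.
\end{gather*}
The field $\Psi$ vanishes near $t=0$, and its contributions to \eqref{eq:adm}
cancel identically. So $(X,Y)$ is admissible for $\eta_T$.

We expand the derivatives of $\Psi$ by the Leibniz rule. By \eqref{eq:slow},
Lemma~\ref{lem:bands} and H\"older's inequality, a term in which some
derivative falls on $\Phi_{j,D}$ is $O(1/M)$ in $L^p$. The same is true when
$\d_t$ falls on the cutoff, since $M/T=M\kappa_0^2$ and
$\|\Psi_{j,D}\|_{L^p}\le C(M\kappa_0)^{-2}$. The other terms are given by
\eqref{eq:pot}, and are bounded in $L^p$. In these terms, replacing the cutoff
by $1$ costs $O(M^{-1/p})$ in $\|\cdot\|_{p,T}$. With the second point of
Lemma~\ref{lem:bands}, we obtain
\begin{equation}\label{eq:XY}
\|X-F(\mathbf Z)\|_{p,T}+\|Y-G(\mathbf Z)\|_{p,T}\longrightarrow0.
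\end{equation}
In particular $\|X\|_{p,T}$ is bounded. Since $A^H\to A_*$,
\begin{equation*}
\|A^H(X)-Y\|_{p',T}=\|A_*(F(\mathbf Z))-G(\mathbf Z)\|_{p',T}+o(1).
\end{equation*}
The field $\mathbf Z$ is stationary. Its value at a point converges in law to
$\mathbf W$, and all its moments are bounded. The right-hand side therefore
tends to the left-hand side of \eqref{eq:defect}. We conclude with
Proposition~\ref{prop:stab}, applied to $A^H$, and \eqref{eq:XY}.
\end{proof}

\section{Proofs of Theorems~\ref{th:sub} and \ref{th:crit}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:sub}}

The exponents \eqref{eq:exp} solve the system
\begin{equation*}
2\zeta=2+(m-1)\alpha,\qquad 2\alpha+\zeta=d_c-d+1.
\end{equation*}
By the second relation, $R^{2-\alpha}\xi(R^2t,R^\zeta x,Ry)$ has the law of
$\xi$. By the first relation and by uniqueness, $h_R$ then has the law of the
solution $u_R$ of \eqref{eq:main} with nonlinearity $A^{R^\alpha}$ and source
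$\rho_R*\xi$, where $\hat\rho_R(k,k')=\hat\rho(R^{-\zeta}k,R^{-1}k')$. The
same computation shows that the law of $h_*$ is invariant.

As $R\to\infty$, $A^{R^\alpha}\to A_*$, and $\hat\rho_R\to1$ pointwise and
boundedly. Since $d<d_c$, the function $\min(T^2,r^{-4})$ is $\mu$-integrable.
Hence $Z[\rho_R*\xi]\to Z[\xi]$ in $\mathcal E^p$, and Lemma~\ref{lem:limit}
gives $u_R\to h_*$ in $\mathcal E^p$. By Proposition~\ref{prop:exist} and the
first point of Lemma~\ref{lem:G},
\begin{equation*}
\E|u_R(t,z)-h_*(t,z)|=\E|u_R(t)-h_*(t)|\longrightarrow0,
\quad\forall t>0,\ z\in\R^d.
\end{equation*}
This is the asserted convergence. Choosing $R=\sqrt t$, we get the three
asymptotic formulas, with
\begin{equation*}
c=\E|h_*(1)|,\qquad c_q=\|h_*\|_{q,1},\qquad S(z)=\E|h_*(1,z)-h_*(1,0)|,
\end{equation*}
provided that these numbers are positive.

If $c$ or $c_q$ were zero, $h_*$ would vanish identically by self-similarity.
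The equation would then force $\xi=0$ for $t>0$, which is absurd. Since $A_*$
is odd, $h_*(1)$ is symmetric, so it is not a constant. The translations act
continuously on $L^1$, so $S$ is continuous and $S(0)=0$. They are also
mixing. As $|z|\to\infty$, $S(z)$ therefore tends to the mean distance between
two independent copies of $h_*(1)$, which is positive. Finally
$S(lz)\le lS(z)$ for every integer $l\ge1$, so $S(z)>0$ for $z\ne0$. \qed

\subsection{Proof of Theorem~\ref{th:crit}}

The properties of $\X$ were proved in Lemma~\ref{lem:control}. We keep the
notations of Section~\ref{sec:error}, and set
$\delta'=(C_m\delta/c_0)^{1/m}$. The field $F(\mathbf Z)$ is stationary. By
\eqref{eq:fixed}, Proposition~\ref{prop:error} and homogeneity,
\begin{equation}\label{eq:last}
\limsup_{T\to\infty}\E\big|u(T,z_i)-F(\mathbf Z(T,z_i))\big|\le6\delta',
\quad1\le i\le n.
\end{equation}
By Lemma~\ref{lem:law}, the vector $(F(\mathbf Z(T,z_i)))_i$ converges in law
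to $(F(\mathbf W^i))_i$. Its second moments are bounded, so the convergence
holds in $\mathcal W_1$.

Apply the recursion \eqref{eq:select} to each $\mathbf W^i$, and call the
result $(\beta^i_j)_j$. If $s_j\le1-\theta_{il}$, the first $j$ blocks of
$\mathbf W^i$ and $\mathbf W^l$ coincide, so $\beta^i_j=\beta^l_j$. The
distinct vectors among $\mathbf W^1_j,\dots,\mathbf W^n_j$ are independent of
each other and of all the earlier blocks. Conditionally on the earlier blocks,
the corresponding variables $\beta^i_j$ are thus independent centered Gaussian
variables with variance $s_j-s_{j-1}$. Consequently $(\beta^i_j)_{i,j}$ has
the law of $(B^i_{s_j}-B^i_{s_{j-1}})_{i,j}$. By \eqref{eq:FG} and
Lemma~\ref{lem:simple}, the laws of $(F(\mathbf W^i))_i$ and $(\X(B^i))_i$ are
at distance at most $2n\delta$. Together with \eqref{eq:last}, this gives
\begin{equation*}
\limsup_{T\to\infty}\mathcal W_1\Big(\big(u(T,z_i)\big)_i,
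\big(\X(B^i)\big)_i\Big)\le n(6\delta'+2\delta).
\end{equation*}
For $1\le q\le p$, we have
$\|F(\mathbf Z)\|_{q,T}\to\|F(\mathbf W)\|_{L^q}$, and
Proposition~\ref{prop:error} yields in the same way
\begin{equation*}
\limsup_{T\to\infty}\Big|\|u\|_{q,T}-\|\X\|_{L^q}\Big|\le\delta'+2\delta.
\end{equation*}
The left-hand sides of the last two inequalities do not depend on $\delta$.
Letting $\delta\to0$ proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{AK17}
{\sc N.~V. Antonov and P.~I. Kakin}, {\em Scaling in erosion of landscapes:
renormalization group analysis of a model with infinitely many couplings},
arXiv:1602.00432, 2016.

\bibitem{AKL20}
{\sc N.~V. Antonov, P.~I. Kakin, and N.~M. Lebedev}, {\em Static approach to
renormalization group analysis of stochastic models with spatially quenched
disorder}, arXiv:1905.04470, 2019.

\bibitem{BDR16}
{\sc V.~Barbu, G.~Da~Prato, and M.~R\"ockner}, {\em Stochastic porous media
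equations}, Lecture Notes in Mathematics 2163, Springer, 2016.

\bibitem{BLP78}
{\sc A.~Bensoussan, J.-L. Lions, and G.~Papanicolaou}, {\em Asymptotic
analysis for periodic structures}, North-Holland, Amsterdam, 1978.

\bibitem{Be26}
{\sc M.~Bernard}, {\em Fluctuations and multifractality in stochastic models
of interface growth and population dynamics}, arXiv:2609.34468, 2026.

\bibitem{BFLR}
{\sc M.~Bernard, A.~A. Fedorenko, P.~Le~Doussal, and A.~Rosso}, {\em The
stochastic porous medium equation in one dimension}, arXiv:2501.10975, 2025.

\bibitem{BC79}
{\sc H.~Br\'ezis and M.~G. Crandall}, {\em Uniqueness of solutions of the
initial-value problem for $u_t-\Delta\varphi(u)=0$}, J. Math. Pures Appl., 58
(1979), pp.~153--163.

\bibitem{CKM26}
{\sc G.~Cannizzaro, T.~Klose, and Q.~Moulard}, {\em Superdiffusive central
limit theorem for a class of driven diffusive systems at the critical
dimension}, arXiv:2601.05945, 2026.

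\bibitem{CSZ17}
{\sc F.~Caravenna, R.~Sun, and N.~Zygouras}, {\em Universality in marginally
relevant disordered systems}, Ann. Appl. Probab., 27 (2017), pp.~3050--3112.

\bibitem{DGG}
{\sc K.~Dareiotis, M.~Gerencs\'er, and B.~Gess}, {\em Porous media equations
with multiplicative space-time white noise}, arXiv:2002.12924, 2020.

\bibitem{DD17}
{\sc C.~Duclut and B.~Delamotte}, {\em Nonuniversality in the erosion of
tilted landscapes}, Phys. Rev. E, 96 (2017), 012149; arXiv:1705.05294.

\bibitem{DGr}
{\sc A.~Dunlap and C.~Graham}, {\em Renormalization flow for the 2D nonlinear
stochastic heat equation: pointwise statistics and universality},
arXiv:2308.11850, 2023.

\bibitem{DG22}
{\sc A.~Dunlap and Y.~Gu}, {\em A forward-backward SDE from the 2D nonlinear
stochastic heat equation}, Ann. Probab., 50 (2022), pp.~1204--1253.

\bibitem{LSU68}
{\sc O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva}, {\em
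Linear and quasi-linear equations of parabolic type}, Translations of
Mathematical Monographs 23, American Mathematical Society, Providence, 1968.

\bibitem{PR98a}
{\sc R.~Pastor-Satorras and D.~H. Rothman}, {\em Stochastic equation for the
erosion of inclined topography}, Phys. Rev. Lett., 80 (1998), pp.~4349--4352.

\bibitem{PR98b}
{\sc R.~Pastor-Satorras and D.~H. Rothman}, {\em Scaling of a slope: the
erosion of tilted landscapes}, J. Stat. Phys., 93 (1998), pp.~477--500.

\bibitem{RY99}
{\sc D.~Revuz and M.~Yor}, {\em Continuous martingales and Brownian motion},
third edition, Springer, Berlin, 1999.

\end{thebibliography}
\end{document}
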